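# The MinA scalar compactness conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov and Sormani conjectured that closed 3-manifolds with nonnegative scalar curvature, bounded volume and diameter, and no small closed minimal surfaces subconverge in the volume preserving intrinsic flat sense, and that the limit has Euclidean tangent cones almost everywhere. We disprove each of these two assertions. Such a sequence can lose part or all of its volume. It can also converge, with no loss of volume, to a space all of whose tangent cones are $(\mathbb R^3,\|\cdot\|_\infty)$. Our examples are 3-spheres with $R\ge 6-1/j$ and $\operatorname{MinA}\ge 4\pi-1/j$, so they also disprove the Marques–Neves sphere stability conjecture.

## 1. Introduction

Write $R_g$ for the scalar curvature of $g$. Let $\operatorname{MinA}(M,g)$ be the infimum of the areas of closed minimal hypersurfaces in $(M,g)$. We allow immersed hypersurfaces, which only strengthens our lower bounds. Intrinsic flat convergence [SW] is *volume preserving* if the volumes converge to the mass of the limit.

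**MinA scalar compactness conjecture** (Gromov–Sormani; see [So1, Conj. 4.6], [So2, Conj. 4.1], and for this wording [PTW, Conj. 1.1]). *Let $M_j$ be closed oriented Riemannian 3-manifolds with*
$$R\ge0,\qquad \operatorname{Vol}\le V,\qquad \operatorname{diam}\le D,\qquad \operatorname{MinA}\ge A>0 .$$

1. *A subsequence converges in the volume preserving intrinsic flat sense.*
2. *The limit has Euclidean tangent cones almost everywhere.*

The limit is also expected to have nonnegative scalar curvature in a generalized sense.

**Sphere stability conjecture** (Marques–Neves; [So2, Conj. 9.1]). *Riemannian 3-spheres with bounded volume and diameter, $R\ge 6-1/j$ and $\operatorname{MinA}\ge4\pi-1/j$ converge to the unit round sphere in the volume preserving intrinsic flat sense.*

### Previous results

Park–Tian–Wang [PTW] proved assertions 1 and 2 under rotational symmetry, and Stufflebeam–Sweeney [SS] proved sphere stability under the same symmetry. Sweeney [Sw] showed that sphere stability fails if MinA is replaced by the width. The compactness conjecture is still stated as a conjecture in the recent papers [MY] and [Ru].

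The known examples with pathological limits fall into three groups.

- **No scalar curvature bound.** Allen–Sormani [AS] obtained Finsler limits of warped products.
- **No MinA bound.** Thin tunnels give non-geodesic limits [BKS] and negatively curved limits [KS]. In dimensions $n\ge4$, Lee–Naber–Neumayer [LNN] and Lee–Topping [LT] changed the limit distance by shortening dense families of curves. Kazaras–Xu [KX1, KX2] discovered how to shorten curves in dimension three, using what they call *drawstrings*. They realized every conformally smaller metric as a uniform limit of distance functions, with no MinA bound asserted.
- **Both bounds, one fixed drawstring.** For drawstrings along a fixed submanifold, Kazaras–Xu proved a MinA bound whose constant may depend on the submanifold. This disproved the intrinsic flat stability conjecture for the torus, and they did the same for the positive mass theorem. Their example on $S^2\times S^1$ in [KX1] satisfies the hypotheses of the compactness conjecture. It converges in the volume preserving sense, and its limit is Riemannian away from one point. It therefore satisfies both assertions above.

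### New results

For a closed Riemannian manifold $(M^n,g)$, let $\mathcal A(M,g)$ be the infimum of the masses of nonzero stationary $(n-1)$-varifolds whose density is at least $1$ almost everywhere. The monotonicity formula [Al1, Si] gives $\mathcal A(M,g)>0$.

For the unit round metric $g_0$ on $S^3$,
$$\mathcal A(S^3,g_0)=4\pi. \tag{1}$$
Indeed, the cone over such a varifold $V$ is stationary in $\mathbb R^4$ and has a point of density at least $1$. Its density at infinity is $\|V\|(S^3)/4\pi$, which is therefore at least $1$ by monotonicity. The equator gives equality.

Let $F:TM\to[0,\infty)$ be continuous and a seminorm on each tangent space. Let $d_F(y,z)$ be the infimum of the $F$-lengths of piecewise $C^1$ paths from $y$ to $z$. If all the seminorms are norms, we call $F$ a *Finsler metric*. For closed oriented $M$, let $M_F$ be the associated integral current space, defined in Section 5. For a Finsler metric it is $(M,d_F,[\![M]\!])$.

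**Theorem A.** *Let $(M^n,g)$ be closed and connected, $n\ge3$. Let $F$ be a continuous field of seminorms with $F\le|\cdot|_g$. There are smooth Riemannian metrics $g_j$ on $M$ such that*

- *(a) $R_{g_j}\ge R_g-1/j$;*
- *(b) $\operatorname{MinA}(M,g_j)\ge\mathcal A(M,g)-1/j$;*
- *(c) $|d_{g_j}-d_F|\le1/j$ on $M\times M$;*
- *(d) $\operatorname{vol}_{g_j}\to\operatorname{vol}_g$ in total variation.*

*If $M$ is oriented, then $(M,g_j)\to M_F$ in the intrinsic flat sense. If $F\ge\lambda|\cdot|_g$ with $\lambda>0$, we may also require*

- *(e) $(1-1/j)\,\lambda\,|\cdot|_g\le|\cdot|_{g_j}\le(1+1/j)\,\lambda^{-1}|\cdot|_g$.*

**Theorem B.** *Each space listed below is the intrinsic flat limit of smooth metrics $g_j$ on $S^3$ with*
$$R_{g_j}\ge6-\tfrac1j,\qquad \operatorname{MinA}\ge4\pi-\tfrac1j,\qquad \operatorname{diam}\le\pi+\tfrac1j,\qquad \operatorname{Vol}\to2\pi^2 .$$

- *(i) $(S^3,h)$, for any Riemannian metric $h\le g_0$. This includes metrics of constant negative scalar curvature. If $h\ne g_0$, no subsequence converges in the volume preserving sense.*
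- *(ii) The zero space. Here $\operatorname{diam}(S^3,g_j)\to0$.*
- *(iii) A disconnected space.*
- *(iv) For any $2<p\le\infty$, a Finsler 3-sphere whose tangent cone at every point is $(\mathbb R^3,\|\cdot\|_p)$. Here the convergence is volume preserving.*

Part (i) disproves assertion 1 of the compactness conjecture. Part (iv) shows that assertion 2 fails even for sequences satisfying assertion 1. Either part disproves the sphere stability conjecture.

By (e), both counterexamples can be taken $(1+\varepsilon)$-bi-Lipschitz to $g_0$, for any $\varepsilon>0$. Rescaling by factors tending to $1$, we can also make either one of the bounds $R\ge6$ and $\operatorname{MinA}\ge4\pi$ exact.

There is an asymptotically flat version as well.

**Theorem C.** *Every 3-dimensional normed space is a pointed Gromov–Hausdorff limit of complete asymptotically flat metrics on $\mathbb R^3$ with positive scalar curvature, no closed minimal surfaces, and ADM mass tending to $0$.*

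### Method

We start from the idea that Lučić–Pasqualetto–Rajala [LPR, §5] use to give an infinitesimally Hilbertian space a non-Hilbertian tangent. A fine network of cheap curves makes a Riemannian distance look like a non-Euclidean norm, while the analytic structure of the space stays Riemannian. We produce the same separation between distances and minimal hypersurfaces.

Our cheap curves are drawstrings. The form of the metric near a curve and the $\log\log$ profile are due to Kazaras–Xu. We give a self-contained variant, because we need segments with endpoints and precise derivative bounds.

The main new step is Proposition 5. As the strings get thinner, every minimal hypersurface of the new metric becomes almost stationary for the original metric. The constants in this estimate depend on the network, but the resulting area bound $\mathcal A(M,g)$ does not. The network can therefore be made arbitrarily dense.

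## 2. The metrics

In Sections 2–4, $(M^n,g)$ is complete and connected, $n\ge3$, and $m=n-2$.

A *system of strings* is a finite family of pairwise disjoint embedded unit speed geodesic segments $\gamma_i:[0,\ell_i]\to M$, together with functions $0\le v_i\in C_c^\infty((0,\ell_i))$. Fix such a system.

Using parallel normal frames, choose $\rho\in(0,1)$ so that the Fermi coordinates
$$(t,x)\in[0,\ell_i]\times\{x\in\mathbb R^{n-1}:|x|\le\rho\}$$
parametrize pairwise disjoint tubes $U_i$. Put $U=\bigcup U_i$ and $r=|x|$. The Christoffel symbols vanish on the axis, so in each tube
$$g=dt^2+|dx|^2+k,\qquad |k|\le Cr^2,\quad|\partial k|\le Cr,\quad|\partial^2k|\le C. \tag{2}$$

Choose $\chi_i\in C_c^\infty((0,\ell_i);[0,1])$ equal to $1$ near $\operatorname{supp}v_i$. Choose open intervals $J_i$ with $\operatorname{supp}\chi_i\subset J_i\Subset(0,\ell_i)$. Set
$$\Gamma=\bigcup_i\gamma_i(\operatorname{supp}\chi_i),\qquad N(s)=\bigcup_i\{t\in J_i,\ r<s\}\quad(0<s\le\rho).$$
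Each $N(s)$ is an open neighbourhood of the compact set $\Gamma$. We drop the index $i$ when working in one tube.

The metrics will depend on a large parameter $T$. **Constants $C,c>0$ may depend on the data just fixed, but not on $T$. The symbol $o(1)$ denotes a quantity that tends to $0$ uniformly as $T\to\infty$, with these data fixed.**

### Two radial profiles

Fix a smooth nondecreasing $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Define
$$r_T=\exp(-e^T),\qquad \psi(r)=\psi_T(r)=\beta\big(T^{-1}\log\log(1/r)\big),\qquad \psi(0)=1 .$$
Then $\psi$ is nonincreasing, equals $1$ near $0$, and vanishes for $r\ge r_T$. Moreover
$$|\psi'|\le\frac{C}{T\,r\log(1/r)},\qquad r|\psi'|+r^2|\psi''|=o(1). \tag{3}$$

Put
$$q(r)=\psi'(r)^2+1-\beta(r/r_T),\qquad \varepsilon_T=\int_0^\rho q(\tau)\,\tau\log(1/\tau)\,d\tau .$$
Thus $q=1+\psi'^2$ on $[0,r_T]$, and $q=0$ for $r\ge2r_T$. We assume $2r_T<\rho/4$. Since $\psi'$ is supported where $T\le\log\log(1/\tau)\le2T$, (3) gives
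$$\varepsilon_T\le C/T+Cr_T^2\log(1/r_T)=o(1).$$

Fix a smooth cutoff $\kappa:[0,\rho]\to[0,1]$, equal to $1$ on $[0,\rho/4]$ and supported in $[0,\rho/2)$. Define
$$b(r)=\int_0^rq(\tau)\,\tau\,d\tau,\qquad w_0(r)=\int_r^\rho\frac{b(\tau)}{\tau}\,d\tau,\qquad w=\kappa w_0 .$$
We have $0\le b\le\varepsilon_T$, and Fubini's theorem gives $0\le w_0\le\varepsilon_T$. Also
$$w_0'=-b/r\le0,\qquad w_0''+w_0'/r=-q .$$

Near $0$ we have $w=\text{const}-r^2/4$, so $w$ is a smooth function of $x$. For $r\ge2r_T$ we have $w_0=b(\rho)\log(\rho/r)$, so $w\to0$ in $C^\infty_{\rm loc}((0,\rho])$. Consequently
$$w+r|w'|+r^2|w''|=o(1),\qquad |w'|\le b(r)/r+C\varepsilon_T. \tag{4}$$
Since $m\ge1$, we also have
$$w''+\frac mr w'\le-q\ \text{ on }(0,\rho/4],\qquad w''+\frac mr w'\le o(1)\ \text{ on }(0,\rho]. \tag{5}$$

### Definition of $g_T$

In each tube let
$$u=v(t)\psi(r),\qquad \hat g=e^{-2mu}dt^2+e^{2u}|dx|^2,\qquad G=\hat g+k,\qquad \varphi=1+\Lambda\chi(t)w(r).$$
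The constant $\Lambda>0$ is fixed in Proposition 1, independently of $T$. Outside $U$ let $G=g$ and $\varphi=1$. Define
$$g_T=\varphi^{4/m}\,G .$$

Let $Z_T=\bigcup_i\{t\in\operatorname{supp}v_i,\ r\le r_T\}$. Off $Z_T$ we have $G=g$. On $Z_T$, the metric $\hat g$ is uniformly equivalent to the Euclidean metric, and $k=o(1)$.

Hence, for large $T$, $g_T$ is a smooth Riemannian metric that is uniformly equivalent to $g$ and equals $g$ outside $U$. Also $1\le\varphi\le1+o(1)$, and
$$g_T\to g\quad\text{in }C^\infty_{\rm loc}(M\setminus\Gamma). \tag{6}$$
By (3),
$$|\partial\hat g|\le C/r,\qquad|\partial^2\hat g|\le C/r^2. \tag{7}$$
The pointwise estimates below are derived for $r>0$ and extend to the axis by continuity.

**Proposition 1.** *For a suitable $\Lambda$, we have $R_{g_T}\ge R_g-o(1)$ on $M$.*

*Proof.* With $c_n=4(n-1)/m$, the conformal change formula reads
$$\varphi^{(n+2)/m}R_{g_T}=R_G\,\varphi-c_n\Delta_G\varphi. \tag{8}$$

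*On $U\setminus Z_T$.* Here $G=g$. By (2), (4) and (5),
$$\Delta_g(\chi w)=\chi\Big(w''+\frac mrw'\Big)+\chi''w+O\big(r^2|\partial^2(\chi w)|+r|\partial(\chi w)|\big)\le o(1).$$
So (8) gives the claim there, for any fixed $\Lambda$.

*On $Z_T$.* A diagonal metric $\sum_a e^{2f_a}dy_a^2$ has scalar curvature
$$-\sum_ae^{-2f_a}\Big[2\partial_a^2S_a-2\partial_af_a\,\partial_aS_a+(\partial_aS_a)^2+\sum_{l\ne a}(\partial_af_l)^2\Big],\qquad S_a=\sum_{l\ne a}f_l .$$
For $\hat g$, we have $S_a=-mu+(n-2)u=0$ for every $x$-direction $a$. The term for the $t$-direction involves only $u,u_t,u_{tt}$, which are bounded. Hence
$$R_{\hat g}=-m(m+1)e^{-2u}u_r^2+O(1).$$

In coordinates, scalar curvature is the sum of a term linear in the second derivatives of the metric and a term quadratic in the first derivatives. The coefficients depend smoothly on the metric. By (2) and (7),
$$|R_G-R_{\hat g}|\le C\Big(|\partial^2k|+|k|\big(|\partial^2\hat g|+|\partial\hat g|^2\big)+|\partial k|\big(|\partial\hat g|+|\partial k|\big)\Big)\le C .$$
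Since $q=1+\psi'^2$ on $Z_T$, it follows that $R_G\ge-C_1q$ there.

Next, $\sqrt{\det\hat g}=e^u$, and both $u_r$ and $w'$ are nonpositive on $Z_T$. So (5) gives
$$\Delta_{\hat g}w=e^{-2u}\Big(w''+\frac mrw'-u_rw'\Big)\le-e^{-2u}q .$$
By (2), (4) and (7),
$$|\Delta_Gw-\Delta_{\hat g}w|\le C(r^2|w''|+r|w'|)=o(1).$$
As $q\ge1$ on $Z_T$, we obtain $-\Delta_Gw\ge c_1q$ there for large $T$.

The constants $c_1,C_1$ do not depend on $\Lambda$. Fix $\Lambda$ so that
$$c_nc_1\Lambda-2C_1\ge1+2\max_U|R_g| .$$
Near $Z_T$ we have $\chi=1$. For large $T$, the right side of (8) is therefore at least $1+2\max_U|R_g|$ on $Z_T$. Since $\varphi\to1$ uniformly, $R_{g_T}\ge R_g$ there. ∎

## 3. Minimal hypersurfaces

For a metric $h$, a vector field $X$ and a tangent hyperplane $P$, let
$$\operatorname{div}^h_PX=\tfrac12\operatorname{tr}_{h|_P}\big((\mathcal L_Xh)|_P\big).$$

Let $\Sigma$ be any closed immersed minimal hypersurface of $(M,g_T)$, and let $\mu$ be its $g_T$-area measure. For $A\subset M$, the expressions $\mu(A)$ and $\int_A$ refer to the part of $\Sigma$ lying in $A$. In integrands, $P$ is the tangent plane of $\Sigma$. Minimality gives
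$$\int\operatorname{div}_P^{g_T}X\,d\mu=0\qquad\text{for every }C^1\text{ vector field }X. \tag{9}$$
All constants and $o(1)$ terms in this section are independent of $\Sigma$.

In a tube, let $DX$ be the coordinate Jacobian of $X$. For an endomorphism $B$, put $\operatorname{tr}_PB=\sum_\alpha\hat g(Be_\alpha,e_\alpha)$, where $(e_\alpha)$ is a $\hat g$-orthonormal basis of $P$. Let $\nu$ be a $\hat g$-unit normal to $P$, and put $\nu_t=\hat g(\nu,e^{mu}\partial_t)$.

The coordinate projections $\pi_t$ and $\pi_x$ are $\hat g$-orthogonal, so
$$\operatorname{tr}_P\pi_t=1-\nu_t^2,\qquad\operatorname{tr}_P\pi_x=m+\nu_t^2. \tag{10}$$

**Lemma 2.** *In each tube,*
$$\operatorname{div}_P^{g_T}X=\operatorname{tr}_PDX+(n-1)\,\nu_t^2\,X(u)+\frac{2(n-1)}mX(\log\varphi)+O\big(r|X|+r^2|DX|\big).$$

*Proof.* The conformal factor contributes exactly the third term. By (2) and (7), replacing $G$ by $\hat g$ changes the divergence by at most
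$$C\big(|k||\mathcal L_X\hat g|+|\mathcal L_Xk|\big)\le C\big(r|X|+r^2|DX|\big).$$
Finally, for every vector $e$,
$$\tfrac12(\mathcal L_X\hat g)(e,e)=\hat g(DX\,e,e)+X(u)\,\hat g\big((\pi_x-m\pi_t)e,e\big).$$
By (10), $\operatorname{tr}_P(\pi_x-m\pi_t)=(n-1)\nu_t^2$. ∎

The large quantity $X(u)$ appears only with the factor $\nu_t^2$. We control this factor, together with the area near the strings, by testing with a radial vector field, in the spirit of Allard's boundary estimates [Al2]. Put
$$Q=\sup_{0<s\le\rho/2}\frac{\mu(N(s))}s,\qquad I=\int_{N(\rho/2)\cap\{r>0\}}\frac{\nu_t^2}r\,d\mu,\qquad E=\int_{N(\rho/2)}|w'|\,d\mu .$$

**Lemma 3.** *For large $T$, we have $Q+I\le C(\mu(U)+E)$. In particular, $Q$ is finite.*

*Proof.* Fix a smooth function $\eta:M\to[0,1]$, supported in the interior of $U$ and equal to $1$ on $N(\rho/2)$. For $0<s\le\rho/2$, let $\sigma=\sqrt{r^2+s^2}$, and let $Y=(0,x/\sigma)$ in each tube. Then $|Y|\le1$ and
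$$DY=\sigma^{-1}\pi_x-r^2\sigma^{-3}\pi_r ,$$
where $\pi_r$ is the projection onto the radial direction. This projection is also $\hat g$-orthogonal, so $\operatorname{tr}_P\pi_r\le1$. Using (10) and $m\ge1$, we get
$$\operatorname{tr}_PDY\ge\frac{m+\nu_t^2}\sigma-\frac{r^2}{\sigma^3}\ge\frac{s^2}{\sigma^3}+\frac{\nu_t^2}\sigma .$$

We have $Y(u)=ru_r/\sigma$, and by (3), $(n-1)|ru_r|\le\frac12$ for large $T$. Also $|Y(\log\varphi)|\le C|w'|\mathbf 1_{N(\rho/2)}$.

Apply Lemma 2 to $X=\eta Y$. The term containing $d\eta$ and the error term are bounded independently of $s$ and $T$. Hence
$$\operatorname{div}_P^{g_T}(\eta Y)\ge\eta\Big(\frac{s^2}{\sigma^3}+\frac{\nu_t^2}{2\sigma}\Big)-C\mathbf 1_U-C|w'|\mathbf 1_{N(\rho/2)} .$$
By (9),
$$\int_{N(\rho/2)}\Big(\frac{s^2}{\sigma^3}+\frac{\nu_t^2}{2\sigma}\Big)d\mu\le C(\mu(U)+E).$$
On $N(s)$ we have $s^2/\sigma^3\ge2^{-3/2}/s$, which gives the bound on $Q$. Letting $s\to0$ gives the bound on $I$, by monotone convergence. ∎

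**Lemma 4.** *For large $T$, we have $Q+I\le C\mu(U)$ and $E\le o(1)\,\mu(U)$.*

*Proof.* Each shell $N(2^{-l}\rho)\setminus N(2^{-l-1}\rho)$, $l\ge1$, contributes at most $2Q$ to $\int r^{-1}d\mu$. At most $\log_2(1/\tau)$ of these shells meet $\{r>\tau\}$. By Fubini's theorem,
$$\int_{N(\rho/2)}\frac{b(r)}r\,d\mu=\int_0^\rho q(\tau)\,\tau\int_{N(\rho/2)\cap\{r>\tau\}}\frac{d\mu}r\,d\tau\le C\varepsilon_TQ .$$
Here $b(r)/r$ is extended by $0$ to the axis. By (4),
$$E\le C\varepsilon_T\big(Q+\mu(U)\big).$$
Insert this into Lemma 3. Since $Q<\infty$ and $\varepsilon_T\to0$, the term $C\varepsilon_TQ$ can be absorbed on the left. Both claims follow. ∎

**Proposition 5.** *For large $T$, every closed minimal hypersurface of $(M,g_T)$ satisfies*
$$\mu(N(s))\le Cs\,\mu(U)\qquad(0<s\le\rho/2), \tag{11}$$
*and, for every $C^1$ vector field $X$ on $M$,*
$$\Big|\int\operatorname{div}^g_PX\,d\mu\Big|\le o(1)\,\|X\|_{C^1(U)}\,\mu(U). \tag{12}$$

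*Proof.* Inequality (11) is the bound on $Q$ in Lemma 4.

Off $Z_T$ we have $g_T=\varphi^{4/m}g$, so the divergences for $g_T$ and $g$ differ by exactly $\frac{2(n-1)}mX(\log\varphi)$. On $Z_T$ we use Lemma 2. Together these give
$$\big|\operatorname{div}_P^{g_T}X-\operatorname{div}_P^gX\big|\le C\|X\|_{C^1(U)}\Big(\big(1+|\psi'|\nu_t^2\big)\mathbf 1_{Z_T}+\big(w+|w'|\big)\mathbf 1_{N(\rho/2)}\Big).$$
Now $Z_T\subset N(2r_T)$, and $\psi'$ vanishes near the axis. So the integral of the bracket is at most
$$2r_TQ+\sup(r|\psi'|)\,I+\varepsilon_T\,\mu(U)+E .$$
This is $o(1)\mu(U)$, by (3) and Lemma 4. Now (12) follows from (9). ∎

**Corollary 6.** *If $M$ is closed, then $\liminf_{T\to\infty}\operatorname{MinA}(M,g_T)\ge\mathcal A(M,g)$.*

*Proof.* Let $T_j\to\infty$, and let $\Sigma_j$ be closed $g_{T_j}$-minimal hypersurfaces whose areas converge to $A\in[0,\infty)$. We must show that $A\ge\mathcal A(M,g)$.

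Define measures on the compact bundle of tangent hyperplanes of $M$ by
$$V_j(f)=\int f(T\Sigma_j)\,d\mu_j .$$
A subsequence converges weakly to a varifold $V$ of mass $A$. By (12), $V$ is stationary for $g$. Since $N(s)$ is open, (11) gives $\|V\|(N(s))\le CsA$. Hence $\|V\|(\Gamma)=0$.

Suppose that $y\notin\Gamma$ is a subsequential limit of points $y_j\in\Sigma_j$. By (6), the metrics converge smoothly near $y$. The monotonicity formula then gives constants $s_y,C_y>0$ such that, for large $j$ in that subsequence,
$$\mu_j\big(B^{g_{T_j}}_s(y_j)\big)\ge(1-C_ys)\,\omega_{n-1}s^{n-1}\qquad(0<s<s_y).$$
Here $\omega_{n-1}$ is the volume of the unit ball in $\mathbb R^{n-1}$. Passing to the limit shows that $V$ has density at least $1$ at $y$. This applies to every $y\in\operatorname{spt}\|V\|\setminus\Gamma$, and so to $\|V\|$-almost every point.

It remains to show that $V\ne0$. Fix $s_0\in(0,\rho/2]$ with $Cs_0<1$, where $C$ is the constant in (11). Then each $\Sigma_j$ contains a point $y_j\notin N(s_0)$. These points subconverge to some $y\notin\Gamma$. By the previous paragraph, $V$ has density at least $1$ at $y$.

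Thus $V$ is admissible in the definition of $\mathcal A(M,g)$, and $A\ge\mathcal A(M,g)$. ∎

**Corollary 7.** *Suppose some smooth vector field $X$ satisfies $\operatorname{div}_P^gX>0$ for every tangent hyperplane $P$. Then $(M,g_T)$ has no closed minimal hypersurface for large $T$.*

*Proof.* On the compact set $U$ we have $\operatorname{div}_P^gX\ge c>0$. For a closed minimal hypersurface, (12) would give
$$(c-o(1))\,\mu(U)+\int_{M\setminus U}\operatorname{div}_P^gX\,d\mu\le0 .$$
For large $T$ this forces $\mu=0$, which is impossible. ∎

## 4. Distances

**Proposition 8.** *Let $F$ be a Finsler metric with $\lambda|\cdot|_g\le F\le|\cdot|_g$, where $\lambda>0$. Let $K\subset M$ be compact and let $\varepsilon>0$. There is a system of strings such that*
$$(\lambda-o(1))\,|\cdot|_g\le|\cdot|_{g_T}\le(\lambda^{-1}+o(1))\,|\cdot|_g \tag{13}$$
*on $M$, and $|d_{g_T}-d_F|\le\varepsilon$ on $K\times K$ for all large $T$.*

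*Proof.* **The network.** Let $\delta=\lambda\varepsilon/14$, and choose a finite $\delta$-net of $K$ for $d_g$. Join each pair $y,z$ of distinct net points by a broken $g$-geodesic of $F$-length less than $d_F(y,z)+\delta$, made of embedded segments. Since $F$ is continuous, a sufficiently fine polygon inscribed in an almost minimizing path has this property. Let $L$ be the total number of segments, counted with repetition.

We now make the segments disjoint. Consider the unit vectors whose geodesic of a given length meets a given segment. They form a smooth image of a manifold of dimension $n+1$. The unit tangent bundle has dimension $2n-1>n+1$, so this set has measure zero.

We can therefore perturb the segments one at a time to obtain pairwise disjoint embedded geodesic segments $\gamma_1,\dots,\gamma_L$. We do so moving each endpoint, and changing each $F$-length, by less than $\delta/L$.

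The function $-\log F(\gamma_i')$ is continuous and nonnegative. Approximating it from below, choose $0\le v_i\in C_c^\infty((0,\ell_i))$ with
$$e^{-mv_i}\ge F(\gamma_i'),\qquad\int_0^{\ell_i}\big(e^{-mv_i}-F(\gamma_i')\big)\,dt<\delta/L. \tag{14}$$
Then $\lambda\le e^{-mu}\le1\le e^u\le\lambda^{-1}$. Since $k=o(1)$ on $Z_T$ and $\varphi=1+o(1)$, this proves (13).

**Upper bound.** The $g_T$-length of $\gamma_i$ is $(1+o(1))\int e^{-mv_i}dt$. Also $d_{g_T}\le2\lambda^{-1}d_g$ for large $T$.

Between two net points $y,z$, follow the perturbed segments and bridge the gaps, whose total $g$-length is at most $2\delta$. This gives
$$d_{g_T}(y,z)\le d_F(y,z)+3\delta+4\delta/\lambda+o(1).$$
Passing from net points to arbitrary points of $K$ costs at most $2\delta+4\delta/\lambda$ more. Hence, for large $T$,
$$d_{g_T}\le d_F+13\delta/\lambda+o(1)\le d_F+\varepsilon\qquad\text{on }K\times K .$$

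**Lower bound.** Define a smooth map $\Pi:M\to M$ by
$$\Pi(t,x)=\big(t,\ (1-\chi(t)\psi_{T/2}(r))\,x\big)$$
in each tube, and as the identity elsewhere. It moves points by at most $r_{T/2}$, and it is the identity where $r\ge r_{T/2}$.

Where $r\le r_{T/2}$, the metric $g$ is Euclidean up to $o(1)$, and (3) gives
$$D\Pi=\pi_t+(1-\chi\psi_{T/2})\,\pi_x+o(1).$$
So $|d\Pi(\xi)|_g\le(1+o(1))|\xi|_g$ for every tangent vector $\xi$. We claim that
$$F(d\Pi(\xi))\le(1+o(1))\,|\xi|_{g_T}. \tag{15}$$

Off $Z_T$, this follows from $F\le|\cdot|_g$ and $g\le g_T$.

On $Z_T$, the function $\chi\psi_{T/2}$ takes its maximum value $1$, so its differential vanishes. Hence $d\Pi(\xi)=dt(\xi)\,\gamma'(t)$. By (14) and $u\le v$,
$$F(d\Pi(\xi))\le e^{-mv}|dt(\xi)|\le e^{-mu}|dt(\xi)|\le|\xi|_{\hat g}\le(1+o(1))\,|\xi|_{g_T}.$$
This proves (15).

Integrating (15) along paths gives
$$d_F(y,z)\le(1+o(1))\,d_{g_T}(y,z)+2r_{T/2}.$$
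Since $d_{g_T}$ is uniformly bounded on $K\times K$, we conclude that $d_F\le d_{g_T}+o(1)$ there. ∎

## 5. Intrinsic flat limits

Let $(M,g)$ be closed and oriented. We use the metric currents of Ambrosio–Kirchheim [AK]. The mass measure $\|S\|$ of an $n$-current $S$ is the least measure such that
$$|S(f\,d\pi_1\wedge\dots\wedge d\pi_n)|\le\prod_i\operatorname{Lip}(\pi_i)\int|f|\,d\|S\| \tag{16}$$
for all Lipschitz functions $\pi_i$ and bounded Borel functions $f$.

Let $d$ be a pseudodistance on $M$ bounded by a multiple of $d_g$. The map
$$\iota_d:M\to C(M),\qquad\iota_d(y)=d(y,\cdot),$$
satisfies $\|\iota_d(y)-\iota_d(z)\|_\infty=d(y,z)$. Let $S_d=(\iota_d)_\#[\![M]\!]$. Let $M_d$ be the integral current space determined by $S_d$; its points are those where $\|S_d\|$ has positive lower $n$-density [SW].

If $d$ is bi-Lipschitz to $d_g$, then $M_d=(M,d,[\![M]\!])$. We write $M_F=M_{d_F}$.

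The next estimate is standard; compare the appendix of [HLS].

**Lemma 9.** *If $d,d'\le L\,d_g$, then the intrinsic flat distance between $M_d$ and $M_{d'}$ is at most*
$$(n+1)L^n\operatorname{Vol}(M,g)\,\sup|d-d'| .$$

*Proof.* Let $H(s,y)=(1-s)\iota_d(y)+s\,\iota_{d'}(y)$ and $B=H_\#[\![[0,1]\times M]\!]$. Then $\partial B=S_{d'}-S_d$.

The map $H$ is $L$-Lipschitz in $y$ and $\sup|d-d'|$-Lipschitz in $s$. Given 1-Lipschitz functions $\pi_0,\dots,\pi_n$, expand the Jacobian of $(\pi_i\circ H)_i$ along the $s$-column. By Hadamard's inequality, its absolute value is at most $(n+1)L^n\sup|d-d'|$ almost everywhere. This gives the required bound on the mass of $B$. ∎

A 1-Lipschitz map onto a non-Euclidean normed space can preserve mass, as noted for instance in [BCS]. We need the following version.

**Lemma 10.** *Let $F$ be a Finsler metric. Suppose that at every point there is a $g$-orthonormal coframe $\theta^1,\dots,\theta^n$ with*
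$$\max_i|\theta^i|\le F\le|\cdot|_g .$$
*Then the mass measure of $M_F$ is $\operatorname{vol}_g$.*

*Proof.* Let $S=[\![M]\!]$, regarded as a current in $(M,d_F)$. The identity $(M,d_g)\to(M,d_F)$ is 1-Lipschitz, so $\|S\|\le\operatorname{vol}_g$.

Fix $y\in M$ and $\varepsilon\in(0,1)$. Choose coordinates $f^1,\dots,f^n$ near $y$ with $df^i=\theta^i$ at $y$. On a neighbourhood of $y$ we have
$$|df^i|\le(1+\varepsilon)F,\qquad|df^1\wedge\dots\wedge df^n|_g\ge1-\varepsilon .$$
Almost minimizing $F$-paths between points of a sufficiently small ball $B$ around $y$ stay in this neighbourhood. So each $f^i|_B$ is $(1+\varepsilon)$-Lipschitz for $d_F$. Extend these functions to $M$ with the same Lipschitz constant.

For every Borel set $A\subset B$, (16) now gives
$$(1-\varepsilon)\operatorname{vol}_g(A)\le(1+\varepsilon)^n\|S\|(A).$$
Cover $M$ by finitely many such balls, and then let $\varepsilon\to0$. ∎

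## 6. Proofs of the theorems

### Proof of Theorem A

First suppose that $F\ge\lambda|\cdot|_g$ with $\lambda>0$. For each $j$, take the system of strings given by Proposition 8 with $K=M$ and $\varepsilon=1/j$. With this system fixed, let $g_j=g_T$ for a sufficiently large $T$.

- Proposition 1 gives (a).
- Corollary 6 gives (b).
- Proposition 8 gives (c) and (e).
- By (6), (13) and dominated convergence, we can make the total variation of $\operatorname{vol}_{g_j}-\operatorname{vol}_g$ at most $1/j$. This gives (d).

Intrinsic flat convergence follows from (c), (e) and Lemma 9.

For general $F$, put $F_l=\max(F,|\cdot|_g/l)$. The $F_l$-length of each path decreases to its $F$-length, so $d_{F_l}$ decreases to $d_F$ pointwise. All these pseudodistances are bounded by $d_g$. They are therefore equicontinuous, and the convergence is uniform. In the oriented case, Lemma 9 gives $M_{F_l}\to M_F$.

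Apply the first case to each $F_l$ and take a diagonal sequence. This is possible because the bounds in (a), (b) and (d) do not depend on $l$. ∎

### Proof of Theorem B

Apply Theorem A to $(S^3,g_0)$. For every $F\le|\cdot|_{g_0}$, the four displayed conditions follow from (a)–(d) and (1). Let $\theta^1,\theta^2,\theta^3$ be a left-invariant $g_0$-orthonormal coframe on $S^3=SU(2)$.

**(i)** Take $F=|\cdot|_h$. If $h\ne g_0$, the limit has mass $\operatorname{Vol}(S^3,h)<2\pi^2$. Intrinsic flat limits are unique [SW], so no subsequence converges in the volume preserving sense. For an example of negative curvature, the Berger metric
$$h=(\theta^1)^2+\tfrac19\big((\theta^2)^2+(\theta^3)^2\big)\le g_0$$
has scalar curvature $-90$.

**(ii)** Take $F=0$.

**(iii)** Write $g_0=d\vartheta^2+\sin^2\vartheta\,g_{S^2}$. Choose a continuous function $\alpha:[0,\pi]\to[0,1]$ equal to $1$ near the endpoints and to $0$ on $[\pi/3,2\pi/3]$. Take
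$$F^2=d\vartheta^2+\alpha(\vartheta)^2\sin^2\vartheta\,g_{S^2}.$$
The function $\vartheta$ is 1-Lipschitz for $d_F$, so it descends to a continuous function on $\iota_{d_F}(S^3)$.

The relatively open part where $\pi/3<\vartheta<2\pi/3$ is an arc. An arc carries no mass of an integral 3-current, so this part contains no point of $M_F$. Small round caps about the two poles embed isometrically as relatively open subsets, so both poles belong to $M_F$. Thus $\vartheta$ takes the values $0$ and $\pi$ on $M_F$ but omits $\pi/2$. Hence $M_F$ is disconnected.

**(iv)** Take
$$F(\xi)=\big\|(\theta^1(\xi),\theta^2(\xi),\theta^3(\xi))\big\|_p .$$
Since $\|\cdot\|_\infty\le\|\cdot\|_p\le\|\cdot\|_2$, Lemma 10 shows that $M_F$ has mass $2\pi^2$. So the convergence is volume preserving.

By continuity of $F$, the tangent cone of $(S^3,d_F)$ at any point $y$ is $(T_yS^3,F_y)\cong(\mathbb R^3,\|\cdot\|_p)$. By the Mazur–Ulam theorem and the failure of the parallelogram law, this space is not isometric to Euclidean space. ∎

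### Proof of Theorem C

After a linear change of coordinates, the given norm $F$ satisfies $\lambda|\cdot|\le F\le|\cdot|$ on $\mathbb R^3$, for some $\lambda>0$. For $j\ge2$, put
$$\Phi_j(y)=1+\frac1{2j}(1+|y|^2)^{-1/2},\qquad h_j=\Phi_j^4\,g_{\rm Eucl}.$$
The metric $h_j$ is complete and asymptotically flat, with ADM mass $1/j$. Its scalar curvature is positive, because
$$\Delta(1+|y|^2)^{-1/2}=-3(1+|y|^2)^{-5/2}<0 .$$
For the position vector field $X(y)=y$ and every plane $P$,
$$\operatorname{div}_P^{h_j}X=2+4X(\log\Phi_j)\ge2-2/j>0 .$$
Moreover, $\frac\lambda2|\cdot|_{h_j}\le F\le|\cdot|_{h_j}$.

Apply Proposition 8 with $g=h_j$, $K=\{|y|\le j\}$ and $\varepsilon=1/j$. Let $g_j=g_T$ for a sufficiently large $T$.

The metric $g_j$ equals $h_j$ outside the compact set $U$, so its ADM mass is $1/j$. Since $R_{h_j}$ has a positive minimum on $U$, Proposition 1 gives $R_{g_j}>0$. By Corollary 7, $g_j$ has no closed minimal surface.

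Finally, the $g_j$ are uniformly bi-Lipschitz to the Euclidean metric by (13), and $d_{g_j}(y,z)\to F(y-z)$ locally uniformly. This gives pointed Gromov–Hausdorff convergence to $(\mathbb R^3,F)$. ∎

**Remark.** The negatively curved limits in Theorem B(i) lose volume, and the volume preserving limits in Theorem B(iv) are not Riemannian. Our results do not decide the separate question of whether a smooth Riemannian manifold that is a volume preserving limit of manifolds with $R\ge0$ must itself have $R\ge0$.
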